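\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Haj\'os's Cycle Decomposition Conjecture Holds Asymptotically\\ for Large Minimum Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Haj\'os conjectured that every $n$-vertex Eulerian graph decomposes into at most $\frac{n-1}{2}$ cycles. The recent proofs of the Erd\H{o}s--Gallai conjecture, by OpenAI and by Kim, give $O(n)$ cycles with an unspecified constant. We show that $(\frac12+\eps)n$ cycles suffice once the minimum degree exceeds a constant depending only on $\eps$. Under this degree condition, an arbitrary graph decomposes into $(\frac32+\eps)n$ cycles and edges, and also into $(\frac12+\eps)n$ paths. All three constants are optimal, and the bounds were previously known for linear minimum degree. With no degree condition, we show that every graph decomposes into $(\frac12+\eps)n$ cycles and $O_\eps(n)$ edges, where $\frac12$ is again optimal.
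\end{abstract}

\section{Introduction}

How few cycles are enough to partition the edges of a graph? Such a partition exists exactly when the graph is \emph{Eulerian}, meaning that all its degrees are even. A cycle uses at most two edges at any vertex, so a complete graph of odd order $n$ needs $\frac{n-1}{2}$ cycles. In the 1960s, Haj\'os (see~\cite{lovasz}) proposed that no graph needs more.

\begin{conj}\label{conj:hajos}
Every $n$-vertex Eulerian graph has a decomposition into at most $\frac{n-1}{2}$ cycles.
\end{conj}

Every graph is the edge disjoint union of an Eulerian graph and a forest. So Conjecture~\ref{conj:hajos} would give a decomposition of any $n$-vertex graph into fewer than $\frac n2$ cycles and fewer than $n$ single edges. Erd\H{o}s~\cite{erdos} observed that some graphs do need $(\frac32-o(1))n$ cycles and edges. The weaker statement that $O(n)$ cycles and edges always suffice is the conjecture of Erd\H{o}s and Gallai (see~\cite{egp}).

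\head{Paths and covers.}
Lov\'asz~\cite{lovasz} proved that $\frac n2$ parts suffice if both paths and cycles are allowed. Gallai conjectured that a connected graph decomposes into $\lceil\frac n2\rceil$ paths, and the best general bound is $\lfloor\frac{2n}{3}\rfloor$, due to Dean and Kouider~\cite{dk} and Yan~\cite{yan}. If the cycles may share edges, then the Erd\H{o}s--Gallai conjecture was proved by Pyber~\cite{pyber} and Haj\'os's conjecture by Fan~\cite{fan}.

\head{The Erd\H{o}s--Gallai conjecture.}
Removing longest cycles greedily gives $O(n\log n)$ cycles and edges. Conlon, Fox and Sudakov~\cite{cfs} lowered this to $O(n\log\log n)$, and Buci\'c and Montgomery~\cite{bm} to $O(n\log^\star n)$. In 2026 the conjecture was proved by OpenAI~\cite{openai} and, by a different argument, by Kim~\cite{kim}. These proofs establish Conjecture~\ref{conj:hajos} up to an unspecified constant factor.

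\head{The leading constant.}
Gir\~ao, Granet, K\"uhn and Osthus~\cite{ggko} obtained the conjectured constants for large graphs of minimum degree at least $\alpha n$, where $\alpha>0$ is fixed. Such a graph decomposes into $(\frac12+o(1))n$ paths, into $(\frac32+o(1))n$ cycles and edges, and, if it is Eulerian, into $(\frac12+o(1))n$ cycles.

\medskip
Our first result applies to all graphs. It strengthens the Erd\H{o}s--Gallai bound by making the number of cycles asymptotically optimal.

\begin{theorem}\label{thm:all}
For every $\eps>0$ there is $C$ such that every $n$-vertex graph has a decomposition into at most $(\frac12+\eps)n$ cycles and at most $Cn$ edges.
\end{theorem}

Our main result removes the surplus edges. It replaces the linear minimum degree in all three bounds of~\cite{ggko} by a constant.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $d$ such that the following hold for every $n$-vertex graph $G$ with minimum degree at least $d$.
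\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item If $G$ is Eulerian, then it has a decomposition into at most $(\frac12+\eps)n$ cycles.
\item $G$ has a decomposition into at most $(\frac12+\eps)n$ cycles and at most $n-1$ edges.
\item $G$ has a decomposition into at most $(\frac12+\eps)n$ paths.
\end{enumerate}
\end{theorem}

Thus the optimal constant in the Erd\H{o}s--Gallai problem tends to $\frac32$ as the minimum degree tends to infinity. We do not prove Conjecture~\ref{conj:hajos} itself. In Section~\ref{sec:final} we show that removing either the error term or the degree condition from part (a) would prove it in full.

The starting point is Kim's idea~\cite{kim} of deleting cycles which are long compared with the degrees of their vertices. In the graph that remains, Kim finds a subgraph of polynomial minimum degree in which a twelfth of the vertices have almost no other neighbours. We refine this to a decomposition into nearly dense pieces which barely overlap. Two further ingredients give the sharp constant. The first decomposes a nearly dense piece on $k$ vertices using only $(\frac12+o(1))k$ cycles, up to a small remainder. The second absorbs the last $O(n)$ edges into cycles. It spends half a cycle on certain vertices, and we can arrange that almost none of them have already paid for a piece.

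The only decomposition theorem we quote is that of Lov\'asz. In particular, the argument contains a proof of the Erd\H{o}s--Gallai conjecture.

\section{Preliminaries}

\subsection{Notation}
Graphs are finite and simple, and logarithms are natural. We write $|G|$ and $e(G)$ for the numbers of vertices and edges of $G$, and $d_G(v)$ and $N(v)$ for the degree and neighbourhood of $v$. A \emph{graph on $W$} has all its edges inside $W$. A decomposition is a partition of the edge set, and ``$t$ cycles and edges'' means $t$ parts in total. A \emph{linear forest} is a union of vertex disjoint paths. A \emph{cherry} is a path with two edges, and a \emph{short path} is an edge or a cherry.

A \emph{list} of a vertex $u$ is a set $L(u)\subseteq N(u)$. The edges $uz$ with $z\in L(u)$ are the \emph{list edges of $u$}. We write $a\ll b$ if $b$ is chosen sufficiently large in terms of $a$ and all earlier constants.

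\subsection{Proof sketch}

\head{Reducing to dense pieces.}
Fix a small $\eta>0$. Following Kim, we delete any cycle containing $D^{1+\eta}$ vertices of degree at most $D$, for any large $D$. Since $\sum_t t^{-1-\eta}$ converges, this happens at most $\eps n$ times. What remains consists of $O(n)$ edges, a graph on $\eps n$ vertices, and pieces whose orders sum to at most $(1+\eps)n$. A typical vertex in a piece of order $k$ has degree at least $k^{0.99}$ there.

\head{Decomposing a piece.}
As in~\cite{cfs,bm}, we find paths by Lov\'asz's theorem and close them with reserved edges through a random vertex set which they avoid. Splitting the graph so that such a set exists normally multiplies the number of paths by a constant. We instead split it along the lines of an affine plane. Paths from parallel lines are vertex disjoint, so one cycle can carry paths from all but one line of a parallel class, and the omitted line supplies the connections. Theorem~\ref{thm:all} then follows by induction on $n$, as the remainder consists of $O(n)$ edges and a graph on few vertices.

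\head{Absorbing the last edges.}
When the minimum degree is large, every vertex can reserve many edges into a tiny set $Z$. These edges link most of the leftover edges into long cycles. The obstruction is a family of vertices whose leftover edges go to the same few vertices, as in $K_{2,n}$. We cover such edges by balanced complete bipartite graphs, at a cost of half a cycle per vertex of the family. To prevent the vertices of a piece from paying twice, we give each piece its own reserve and keep the maximum degree of its leftover edges small.

\subsection{Organisation of the paper}
Section~\ref{sec:structure} finds the pieces. Section~\ref{sec:dense} decomposes them and proves Theorem~\ref{thm:all}. Section~\ref{sec:absorb} develops the absorption argument, which is used in Section~\ref{sec:proof} to prove Theorem~\ref{thm:main}.

\subsection{Concentration}
We use Chernoff's bound in the following form. If $X$ is a sum of independent indicator variables with mean $\mu$, and $0<\delta\le1$, then $\mathbb{P}(|X-\mu|>\delta\mu)\le 2e^{-\delta^2\mu/3}$.

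\subsection{Lov\'asz's theorem}

\begin{theorem}[Lov\'asz~\cite{lovasz}]\label{thm:lovasz}
A graph with $m$ vertices has a decomposition into at most $\lfloor m/2\rfloor$ paths and cycles.
\end{theorem}

The next statement is what the proof of~\cite[Corollary~22]{bm} gives.

\begin{corollary}\label{cor:forests}
A graph with $m$ vertices has a decomposition into $\lceil m/2\rceil$ linear forests, each with at most two paths, such that every vertex is an endvertex of at most two paths in total.
\end{corollary}

\begin{proof}
Join a new vertex to all vertices of even degree, and apply Theorem~\ref{thm:lovasz} to get at most $\lceil m/2\rceil$ paths and cycles. Each old vertex ends an odd number of paths. Hence there are exactly $\lceil m/2\rceil$ paths and no cycles. As the paths have at most $m+1$ ends, each old vertex ends exactly one. Deleting the new vertex splits each path into at most two, and adds at most one end at each old vertex.
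\end{proof}

\section{Long cycles and dense pieces}\label{sec:structure}

\subsection{Graphs without long cycles}
The following separator lemma appears in a similar form in~\cite[Section~3]{kim}.

\begin{lemma}\label{lem:bags}
Let $2\le L\le s$, where $s$ is an integer, and let $G$ have no cycle longer than $L$. Then there are vertex sets, called \emph{bags}, such that every vertex and every edge of $G$ lies within a bag, each bag has size at most $3s$, and their sizes sum to at most $(1+L/s)|G|$.
\end{lemma}

\begin{proof}
Take a depth-first search forest of $G$ and join its roots to an artificial root, which will belong to no bag. Every edge of $G$ joins a vertex to an ancestor, and the tree path between them has at most $L$ vertices.

While at least $s$ vertices of $G$ remain, choose a deepest vertex $x$ with at least $s$ proper descendants. The subtree at each child of $x$ has at most $s$ vertices, so some union $S$ of these subtrees has $s\le|S|\le2s$. Form a bag from $S$ and the last $\lfloor L\rfloor$ vertices of $G$ on the path from the root to $x$ (or all of them, if there are fewer). This bag contains every remaining edge meeting $S$. Delete $S$ and continue. There are at most $|G|/s$ steps, and the vertices left at the end form the last bag.
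\end{proof}

\subsection{Linking short paths}
Our next lemma adapts Kim's argument for finding a cycle through many cherries~\cite[Section~4]{kim}. We also record which edges the cycle uses, so that the lemma can be iterated.

\begin{lemma}\label{lem:link}
Let $\cP$ be a family of $m$ vertex disjoint short paths in an $N$-vertex graph, and let each of their endvertices have a list of size at least $D$. If $t:=Dm/(32N)\ge1$, then there are a cycle $C$ and a family $\cQ\subseteq\cP$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},itemsep=0pt]
\item $C$ contains at least $t$ paths of $\cQ$, and it contains all but at most one path of $\cQ$.
\item The edges of $C$ outside the paths of $\cQ$ are list edges of endvertices of these paths, with at most two taken from each list.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=8t$, so that $8\le h\le D/2$. Say that a path \emph{sees} the vertices in the lists of its ends. Start with $\cP'=\cP$ and with $Z$ the whole vertex set. Repeatedly delete from $Z$ a vertex seen by fewer than $h$ paths of $\cP'$, or delete from $\cP'$ a path with an end $u$ such that $|L(u)\cap Z|<D/2$. Deleting a vertex removes fewer than $2h$ entries from the lists of the current paths, so fewer than $2hN=mD/2$ entries are removed in all. Each deleted path has lost more than $D/2$ entries. Hence $\cP'$, and so also $Z$, is non-empty when the process stops.

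Take a longest sequence $z_1,P_1,z_2,P_2,\dots$ of pairwise disjoint vertices $z_i\in Z$ and paths $P_i\in\cP'$ in which $z_i$ is in the list of one end of $P_i$ and $z_{i+1}$ is in the list of the other. The sequence forms a path $Q$.

Suppose that the sequence ends with a path, and let $u$ be the last vertex of $Q$. By maximality, all of the at least $h$ vertices of $L(u)\cap Z$ lie on $Q$. Let $y$ be the earliest, and form $C$ from the edge $uy$ and the segment of $Q$ from $y$ to $u$.

Suppose instead that it ends with a vertex $z$. At least $h$ paths $P\in\cP'$ have an end $u_P$ with $z\in L(u_P)$, and by maximality they all meet $Q$. Walk along $P$ from $u_P$ to the first vertex $y_P$ on $Q$. The vertices $y_P$ are distinct. Choose $P$ so that $y=y_P$ is earliest on $Q$, and form $C$ from the segment of $Q$ from $y$ to $z$, the edge $zu_P$, and the segment of $P$ from $u_P$ to $y$.

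In both cases the segment of $Q$ starting at $y$ has at least $h$ vertices. If it contains exactly $j$ of the paths $P_i$, then it has at most $3j+(j+1)+2$ vertices, so $j\ge(h-3)/4\ge t$. Let $\cQ$ consist of these $j$ paths together with, in the first case, the path $P_i$ through $y$ if there is one, and, in the second case, the path $P$. Then (i) holds. The path $Q$ takes at most one edge from each list and only one further list edge is used, which gives (ii).
\end{proof}

\begin{corollary}\label{cor:cover}
Let $\Delta\ge1$ and $D\ge2\Delta$. Let $\cP$ be a family of edge disjoint short paths in an $N$-vertex graph, with each vertex on at most $\Delta$ of them. Suppose each endvertex has a list of size at least $2D$, no edge is a list edge of two vertices, and no list edge lies on a path of $\cP$. Then the paths of $\cP$, together with some list edges, decompose into $O(\Delta N\log D/D)$ cycles and edges.
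\end{corollary}

\begin{proof}
We may assume that $\cP\ne\emptyset$, so $D<N$. Let $T=96\Delta N/D$. While $M\ge T$ paths remain, choose at least $M/(3\Delta)$ vertex disjoint ones greedily, and apply Lemma~\ref{lem:link} to them with the unused list edges. Take the cycle $C$ and the at most two edges of $\cQ$ which it misses, and discard the at least $M/T$ paths in $\cQ$. A list loses at most two edges for each discarded path ending at its owner, so it always retains at least $D$ edges. Initially $M\le\Delta N\le DT$, so $M<T$ after $O(T\log D)$ steps. Take the edges of the remaining paths singly.
\end{proof}

\subsection{Almost decomposing a graph into dense pieces}

\begin{prop}\label{prop:structure}
For all $0<\eps<1$ and $k_0$ there is $C$ such that the following holds. Every $n$-vertex graph $G$ has disjoint vertex sets $W,S_1,\dots,S_r$ and a decomposition into at most $\eps n$ cycles, a graph on $W$, and graphs $F,H_1,\dots,H_r$, such that
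\begin{enumerate}[label=\textup{(\roman*)},itemsep=0pt]
\item $S_i\subseteq V(H_i)\subseteq S_i\cup W$, $|H_i|\ge k_0$, and $d_{H_i}(v)\ge|H_i|^{0.99}$ for every $v\in S_i$,
\item $|W|\le\eps n$ and $\sum_i(|H_i|-|S_i|)\le\eps n$, and
\item $e(F)\le Cn$, and every vertex has at most $|H_i|^{2/3}$ $F$-neighbours in $S_i$, for each $i$.
\end{enumerate}
\end{prop}

We call $H_i$ a \emph{piece} and $S_i$ its \emph{core}. By (i), the core of a piece meets no other piece.

\begin{proof}
Let $T=\lceil10/\eps\rceil$, choose $\eta>0$ with $(1+3\eta)^{T+1}\le1.01$, and let $d$ be sufficiently large. In this proof $o(1)$ denotes a quantity tending to $0$ as $d\to\infty$, uniformly in $G$.

\head{Removing long cycles.}
As long as there are a real $D\ge d$ and a cycle with at least $D^{1+\eta}$ vertices of current degree at most $D$, remove the edges of that cycle. Charge $\max\{t,d\}^{-1-\eta}$ to each of its vertices, where $t$ is the current degree of the vertex. Each cycle produces a total charge of at least $1$. A vertex is charged at most once for each value of $t$, and so at most $(1+1/\eta)d^{-\eta}\le\eps$ in all. Thus at most $\eps n$ cycles are removed. Let $G'$ be the remaining graph, and write $\deg$ for degrees in $G'$. Then
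\begin{equation}\label{eq:light}
\text{for $D\ge d$, each cycle of $G'$ has fewer than $D^{1+\eta}$ vertices $v$ with $\deg v\le D$.}
\end{equation}

\head{Separating the degree scales.}
Let $a_i=d^{(1+3\eta)^i}$. By averaging, there is $0\le i_0<T$ such that, with $D_j=a_{i_0+jT}$, the sets
\[
\Gamma_j=\{v:D_j<\deg v\le D_j^{1+3\eta}\},\qquad j\ge0,
\]
have total size at most $n/T$. Note that $\sum_jD_j^{-\eta}=o(1)$, and that $D_j^{1+3\eta}\le D_{j-1}^{1.01}$ for $j\ge1$.

Call $v$ \emph{$j$-low} if $\deg v\le D_j$, and \emph{$j$-high} if $\deg v>D_j^{1+3\eta}$. Let $X_j$ be the vertex set of a maximal family of vertex disjoint cherries in $G'$ with $j$-low centres and $j$-high ends. Lemma~\ref{lem:link}, with whole neighbourhoods as lists, and~\eqref{eq:light} show that there are at most $32nD_j^{-2\eta}$ cherries in this family. So $|X_j|\le96nD_j^{-2\eta}$.

Let $E_j$ be the set of edges of $G'$ which avoid $X_j$ and join a $j$-low vertex to a $j$-high vertex. By maximality,
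\begin{equation}\label{eq:one}
\text{each $j$-low vertex lies on at most one edge of $E_j$.}
\end{equation}
Hence the set $Y_j$ of vertices on more than $D_j^{1/2}$ edges of $E_j$ has size at most $nD_j^{-1/2}$.

Let $W_0=\bigcup_j(\Gamma_j\cup X_j\cup Y_j)$, so $|W_0|\le(1/T+o(1))n$. For $j\ge1$, let $I_j=\{v:D_{j-1}<\deg v\le D_j\}$, and set
\[
V_j=I_j\setminus W_0\qquad\text{and}\qquad A_j=I_j\cup\Gamma_j\cup X_{j-1}\cup X_j\cup Y_j.
\]
Then $A_j\setminus V_j\subseteq W_0$ and $\sum_{j\ge1}|A_j\setminus V_j|\le(2/T+o(1))n$. Every vertex of $V_j$ is $j$-low and $(j-1)$-high.

Call an edge $vy$ of $G'$ \emph{stray} if $v\in V_j$ and $y\notin A_j$ for some $j\ge1$. There are two kinds. In the first kind, $y$ is $j$-high, $vy\in E_j$ and $y\notin Y_j$. By~\eqref{eq:one}, each $v$ has at most one such edge. In the second kind, $y$ is $(j-1)$-low and $vy\in E_{j-1}$. Each $y$ has at most one such edge over all $j$. Indeed, if it had them to $v\in V_j$ and $v'\in V_{j'}$ with $j\le j'$, then both would belong to $E_{j-1}$, so $v=v'$ by~\eqref{eq:one}. Thus there are at most $2n$ stray edges, and
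\begin{equation}\label{eq:stray}
\text{each vertex outside $A_j$ has at most $D_j^{1/2}$ $G'$-neighbours in $V_j$.}
\end{equation}

\head{Cutting each scale into pieces.}
For $j\ge1$, let $G_j$ have vertex set $A_j$ and contain the edges of $G'[A_j]$ which meet $V_j$. At least half the vertices of any cycle in $G_j$ are $j$-low, so by~\eqref{eq:light} its length is at most $2D_j^{1+\eta}$. Apply Lemma~\ref{lem:bags} to $G_j$ with $s=\lceil D_j^{1+2\eta}\rceil$. The bags have size at most $D_{j-1}^{1.01}$ and total size at most $|A_j|+2nD_j^{-\eta}$.

Let $W_j$ consist of the vertices of $V_j$ which lie in two or more of these bags, or have degree below $D_{j-1}/2$ in $G_j$. A vertex of the latter type is on at least $D_{j-1}/2$ stray edges leaving $A_j$, so $|W_j|\le2nD_j^{-\eta}+4n/D_{j-1}$. Set $W=\bigcup_{j\ge0}W_j$, so that $|W|\le\eps n$.

For each bag $B$ of $G_j$ with $S:=B\cap(V_j\setminus W_j)\ne\emptyset$, form a piece $H$ with vertex set $B$ and core $S$, whose edges are the edges of $G_j$ meeting $S$. These edges lie within $B$, as no other bag of $G_j$ meets $S$. The cores are disjoint and $B\setminus S\subseteq W$, so the pieces are edge disjoint. Core vertices have degree at least $D_{j-1}/2$ in $H$, and $D_{j-1}/2\le|H|\le D_{j-1}^{1.01}$. This gives (i), since $1.01\cdot0.99<1$. Moreover,
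\[
\sum_i(|H_i|-|S_i|)\le\sum_{j\ge1}\big(|A_j\setminus V_j|+|W_j|+2nD_j^{-\eta}\big)\le(2/T+o(1))n,
\]
which gives (ii).

Finally, let $F$ consist of the edges of $G'$ which are in no piece and do not lie inside $W$. Each of them is stray or has a $0$-low end, so $e(F)\le(a_T+2)n$. An edge of $F$ meeting the core $S\subseteq V_j$ of a piece $H$ has its other end outside $A_j$. As $D_j^{1/2}\le|H|^{2/3}$, (iii) follows from~\eqref{eq:stray}.
\end{proof}

\section{Decomposing dense pieces}\label{sec:dense}

\begin{lemma}\label{lem:dense}
For every $0<\eps<1$ there is $k_0$ such that the following holds. Let $H$ have $k\ge k_0$ vertices, and let $S$ be a set of vertices of degree at least $k^{0.99}/2$. Then there is $S^*\subseteq S$ with $|S^*|\le\eps k$ such that $H$ decomposes into
\begin{itemize}[itemsep=0pt]
\item at most $(\frac12+\eps)k$ cycles,
\item a graph on $(V(H)\setminus S)\cup S^*$, and
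\item a graph with at most $900k$ edges and maximum degree at most $k^{0.97}$.
\end{itemize}
\end{lemma}

Several devices in the proof have earlier sources. Splitting along sparse cuts and decomposing locally sparse graphs greedily go back to~\cite{cfs}, and a sparse random reserve is used in~\cite{kim}. Leaving a graph on few vertices for an induction is a feature of~\cite{openai}. Random vertex partitions are used to build linear forests in~\cite{ffj,dgms}, and affine planes are used to assemble trees in~\cite{botler}.

\subsection{Proof of Lemma~\ref{lem:dense}}
Fix a prime $q\ge10/\eps$ and let $k$ be sufficiently large.

\head{Clusters.}
Let $\phi=k^{-0.09}$. Starting from the trivial partition of $V(H)$, split a part into sets $A$ and $B$ whenever there are fewer than $\phi|A||B|$ edges between them. Call the final parts \emph{clusters}, and call edges between clusters \emph{crossing}. Each pair of vertices is separated at most once, so there are at most $k^{1.91}/2$ crossing edges. Let $S^*$ be the set of vertices of $S$ on more than $k^{0.94}$ crossing edges, so $|S^*|\le k^{0.97}$. Put $S'=S\setminus S^*$ and $W=V(H)\setminus S'$.

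A cluster is \emph{big} if it has at least $k^{0.98}$ vertices. There are at most $k^{0.02}$ big clusters, and they cover $S'$ by the degree condition. For a big cluster $Y$, let $Y^+$ consist of $Y$ and all vertices with at least $k^{0.92}$ neighbours in $Y$. Counting crossing edges gives
\begin{equation}\label{eq:plus}
\sum_Y|Y^+|\le k+k^{0.99}.
\end{equation}
Each vertex of $Y$ has at least $\phi(|Y|-1)$ neighbours in $Y$, so each vertex of $Y^+$ has at least $k^{0.88}$.

Fix a big cluster $Y$ and a target vertex $b\in Y^+$. Let $A_0=N(b)\cap Y$, and obtain $A_{i+1}$ from $A_i$ by adding every vertex of $Y$ with at least $\phi|A_i|/2$ neighbours in $A_i$. There are at least $\phi|A_i||Y\setminus A_i|$ edges between $A_i$ and $Y\setminus A_i$, so at least a $\phi/2$ proportion of $Y\setminus A_i$ is added. Hence $A_h=Y$ for $h=\lfloor k^{0.1}\rfloor$. For $v\in Y^+\setminus\{b\}$, define
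\[
N_b(v)=\begin{cases}(N(v)\cap A_i)\setminus\{b\}&\text{if }v\in A_{i+1}\setminus A_i,\\ (N(v)\cap Y)\setminus\{b\}&\text{if }v\in A_0\text{ or }v\notin Y.\end{cases}
\]
Then $|N_b(v)|\ge k^{0.78}$. Any walk which always steps from its current vertex $v$ into $N_b(v)$ lands in $A_0$ at one of its first $h+1$ steps.

\head{Random choices.}
Assign to each vertex an independent uniformly random point of the affine plane $\mathbb{F}_q^2$. For a line $\ell$, let $V_\ell$ be the set of vertices whose point is on $\ell$. Every vertex is in $q+1$ of these sets and every pair of vertices is in at least one. Each of the $q+1$ parallel classes of lines partitions $V(H)$ into $q$ sets.

Let $p=k^{-0.04}$. Independently for each edge $uv$, choose one of four outcomes: put it in a graph $R_1$, make it a list edge of $u$, or make it a list edge of $v$, each with probability $p$, and otherwise do nothing. Let $R$ consist of $R_1$ and the list edges.

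Given $Y,b,v$ as above and a line $\ell$, call $w\in N_b(v)$ \emph{good} if $w\in V_\ell$, $vw\in R_1$, and, in the case $w\in A_0$, also $wb\in R_1$. These events have probability at least $p^2/q$ and are independent for different $w$. We claim that the following hold with probability tending to $1$.
\begin{enumerate}[label=\textbf{R\arabic*},itemsep=0pt]
\item\label{R1} For all $Y,b,v,\ell$ there are at least $k^{0.69}$ good vertices.
\item\label{R2} $|Y^+\cap V_\ell|\le(1+1/q)|Y^+|/q$ for every big cluster $Y$ and line $\ell$.
\item\label{R3} $R$ has maximum degree at most $4k^{0.96}$, and each vertex of $S$ has a list of size at least $k^{0.95}/4$.
\item\label{R4} Every set of $a$ vertices spans at most $200a(1+ak^{-0.02})$ edges of $R$.
\end{enumerate}
The first three follow from Chernoff's bound and a union bound. For \ref{R4}, let $m=\lceil200a(1+ak^{-0.02})\rceil$. A fixed set of size $a\ge1$ spans at least $m$ edges of $R$ with probability at most $(3epa^2/(2m))^m\le k^{-0.02m}\le k^{-4a}$, and there are at most $k^a$ such sets. Fix an outcome satisfying \ref{R1}--\ref{R4}.

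\head{Bundling linear forests.}
Assign each edge outside $R$ which lies within some $Y^+$ to one pair $(Y,\ell)$ such that it lies within $Y^+\cap V_\ell$. By Corollary~\ref{cor:forests} and \ref{R2}, the edges assigned to $(Y,\ell)$ decompose into
\[
m_Y=\left\lceil\frac{(q+1)|Y^+|}{2q^2}\right\rceil
\]
possibly empty linear forests, each with at most two paths.

Fix $Y$ and a parallel class. List its $qm_Y$ forests by running through the $q$ lines cyclically, and cut the list into consecutive blocks of length $q-1$, the last possibly shorter. Call the union of a block a \emph{bundle}. The forests in a block come from distinct parallel lines. So a bundle is a linear forest in $Y^+$ with at most $2q$ paths, and it avoids $V_\ell$ for some line $\ell$. By~\eqref{eq:plus}, the number of bundles is at most
\[
\sum_Y(q+1)\left\lceil\frac{qm_Y}{q-1}\right\rceil\le\left(\frac{(q+1)^2}{2q(q-1)}+o(1)\right)k\le\left(\frac12+\frac\eps2\right)k.
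\]
For each $Y$, a vertex ends at most $2(q+1)$ paths in the bundles. Overall, therefore, each vertex ends at most $2(q+1)k^{0.02}$ paths, and there are at most $2(q+1)k$ paths.

\head{Closing the bundles.}
Take each non-empty bundle in turn, with its cluster $Y$ and an avoided set $V_\ell$. Orient its paths and order them cyclically. We join the last vertex $a$ of each path to the first vertex $b$ of the next by a \emph{connection}. This will be a path in $R_1$ of length at most $h+2$ with non-empty interior in $V_\ell$. All connections will be edge disjoint, and those of one bundle will have disjoint interiors. Each bundle then becomes a single cycle.

The connections have at most $k^{1.11}$ edges in total. Call a vertex \emph{busy} if it is on at least $k^{1/2}$ edges of earlier connections, so at most $2k^{0.61}$ vertices are busy. We never put a busy vertex in the interior of a connection. Thus every vertex is always on at most $k^{1/2}+2+2(q+1)k^{0.02}\le2k^{1/2}$ used edges.

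To connect $a$ to $b$, start at $v=a$. Step to a good vertex $w\in N_b(v)$ which is not busy, has not been used for this bundle, and is such that neither $vw$ nor $wb$ has been used. These conditions exclude at most $2k^{0.61}+2q(h+2)+4k^{1/2}$ vertices, so $w$ exists by \ref{R1}. If $w\in A_0$, finish with the edge $wb$, and otherwise continue from $w$. This gives the required connection.

\head{The remaining edges.}
Let $F$ consist of the edges outside $R$ which lie within no $Y^+$ and not within $W$. The $F$-edges at a vertex of $S'$ are crossing. The $F$-edges at a vertex $x\in W$ go to $S'$, and so to big clusters $Y$ with $x\notin Y^+$. In either case there are at most $k^{0.94}$ of them.

Pair the $F$-edges at each vertex of $W$ into cherries, leaving at most $k$ single edges in all. These cherries and the $F$-edges inside $S'$ are short paths with ends in $S'$. Apply Corollary~\ref{cor:cover} with $\Delta=k^{0.94}$ and $D=k^{0.95}/8$, as \ref{R3} allows. It decomposes these paths and some list edges into $O(k^{0.99}\log k)$ cycles and edges.

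It remains to treat the unused edges of $R$. Suppose $R'\subseteq R$ has at least $800k$ edges, and let $L$ be the length of its longest cycle. Lemma~\ref{lem:bags} with $s=L$, together with \ref{R4}, gives $e(R')\le400k(1+3Lk^{-0.02})$. Hence $L\ge e(R')/(2400k^{0.98})$. Removing $O(k^{0.98}\log k)$ longest cycles one by one therefore leaves fewer than $800k$ edges.

We have used at most $(\frac12+\eps)k$ cycles and $900k$ single edges. The single edges lie in $F\cup R$, which has maximum degree at most $k^{0.97}$. All other edges lie within $W=(V(H)\setminus S)\cup S^*$.\qed

\subsection{Proof of Theorem~\ref{thm:all}}
We may assume $\eps\le\frac12$. Let $\gamma=\eps/10$, take $k_0$ from Lemma~\ref{lem:dense} for $\gamma$, and take $C_*$ from Proposition~\ref{prop:structure} for $\gamma$ and $k_0$. We prove the theorem with $C=2(C_*+1800)$ by induction on $n$, the case $n=0$ being trivial.

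Apply Proposition~\ref{prop:structure}, and then apply Lemma~\ref{lem:dense} to each piece and its core. The orders of the pieces sum to at most $(1+\gamma)n$. We obtain at most $\gamma n+(\frac12+\gamma)(1+\gamma)n\le(\frac12+3\gamma)n$ cycles, at most $(C_*+1800)n$ edges, and a graph on the set $W\cup\bigcup_iS_i^*$, which has at most $3\gamma n$ vertices. By induction, this last graph decomposes into at most $3\gamma n$ cycles and at most $Cn/2$ edges. Adding these gives the result.\qed

\section{Absorbing the leftover edges}\label{sec:absorb}

By Theorem~\ref{thm:all}, we can fix an absolute constant $\Lambda$ such that every $m$-vertex graph decomposes into at most $\Lambda m$ cycles and edges. We need a version of this for cherries.

\begin{corollary}\label{cor:cherries}
Let $\cK$ be a family of edge disjoint cherries with ends in a set $Y$ and centres outside $Y$, in which each vertex is a centre at most $t$ times. Suppose that, for all distinct $x,y\in Y$, at most $\mu(x)$ of the cherries have ends $x$ and $y$. Then their union decomposes into at most $2\Lambda t\sum_{x\in Y}\mu(x)$ cycles and edges.
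\end{corollary}

\begin{proof}
Split $\cK$ into $t$ families, each with distinct centres. Within one family, number the cherries with each given pair of ends $1,2,\dots$. The cherries numbered $i$ form a subdivision of a simple graph on $\{x:\mu(x)\ge i\}$. So they decompose into at most $2\Lambda|\{x:\mu(x)\ge i\}|$ cycles and edges. Sum over $i$ and over the families.
\end{proof}

\subsection{Finding a reserve}
We first find lists whose unused edges are cheap to decompose, provided that their parities are right.

\begin{lemma}\label{lem:reserve}
Let $\eps>0$, let $K$ be even, and let $D$ be sufficiently large in terms of $\eps$ and $K$. Let $U$ be a set of vertices of degree at least $D$ in an $N$-vertex graph. Then there are a set $Z$ of at most $2N\log^2D/D$ vertices and lists $L(u)\subseteq Z$ of size $K$, for $u\in U\setminus Z$, with the following property. Every set of list edges containing an even number from each list decomposes into at most $\eps N$ cycles and edges.
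\end{lemma}

\begin{proof}
Let $M=\lceil\frac12\log^2D\rceil$. Sample each vertex independently with probability $\log^2D/D$. Let $Z$ consist of the sampled vertices and the vertices of $U$ with fewer than $M$ sampled neighbours. By Chernoff's bound a vertex is of the second type with probability at most $1/D$, so we can fix an outcome with $|Z|\le2N\log^2D/D$.

For each $u\in U\setminus Z$, fix a set $L_0(u)$ of $M$ neighbours in $Z$, and independently choose a uniformly random $K$-subset $L(u)$ of it. Let $c_0(x)$ count the sets $L_0(u)$ containing $x$. For $x\ne y$, let $c_0(x,y)$ and $c(x,y)$ count the sets $L_0(u)$ and $L(u)$, respectively, which contain both $x$ and $y$. Then
\[
\E\sum_{y\ne x}c(x,y)\big(c(x,y)-1\big)\le\frac{K^4}{M^4}\sum_{y\ne x}c_0(x,y)^2\le\frac{K^4}{M^3}c_0(x)^2.
\]
By Jensen's inequality, $\mu(x):=\max_{y\ne x}c(x,y)$ has expectation at most $1+K^2M^{-3/2}c_0(x)$. As $\sum_xc_0(x)\le MN$, we can choose the lists so that
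\[
\sum_{x\in Z}\mu(x)\le|Z|+K^2M^{-1/2}N\le\frac{\eps N}{\Lambda K}.
\]
Given an even number of edges from each list, pair them into cherries centred at their owners, and apply Corollary~\ref{cor:cherries} with $t=K/2$.
\end{proof}

\subsection{The absorbing lemma}
In the next lemma, $U$ is the set of vertices which pay half a cycle each. Property (i) will show that few of them lie in the cores of large pieces.

\begin{lemma}\label{lem:absorb}
For all $\eps,C>0$ there are an even integer $K$, an integer $b$ and $\rho>0$ such that the following holds. Let $Z$ be a set of at most $\rho n$ vertices in an $n$-vertex graph, and let each $u\notin Z$ have a list $L(u)\subseteq Z$ of size at least $K$. Let $F$ be a subgraph with at most $Cn$ edges, none of them a list edge. Then there are a vertex set $U$ disjoint from $Z$, and sets $B(z)$ of at most $b$ vertices for $z\in Z$, such that
\begin{enumerate}[label=\textup{(\roman*)},itemsep=0pt]
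\item each $u\in U$ has an $F$-neighbour in $B(z)$ for some $z\in L(u)$, and
\item $F$, together with some list edges, decomposes into at most $\frac12|U|+\eps n$ cycles and at most $\eps n$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $1/\eps,C\ll\Delta_0\ll\Delta_1\ll K\ll b\ll1/\rho$. Shrink each list to size $K$ and split it into halves $L_1(u)$ and $L_2(u)$. For $i\in\{0,1\}$, let $Y_i=Z\cup\{v:d_F(v)>\Delta_i\}$. Then $Y_1\subseteq Y_0$ and $|Y_i|\le(\rho+2C/\Delta_i)n$.

The edges of $F$ inside $Y_0$ decompose into at most $\Lambda|Y_0|\le\eps n/4$ cycles and edges. The other edges of $F$ which avoid $Y_1$ form a graph of maximum degree at most $\Delta_1$. Corollary~\ref{cor:cover}, with the lists $L_1(u)$, covers them with $O(\Delta_1n\log K/K)\le\eps n/4$ cycles and edges. Let $F'$ be the rest of $F$. Each of its edges joins a vertex $x\in Y_1$ to a vertex $u\notin Y_0$, and $d_{F'}(u)\le\Delta_0$.

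For $x\in Y_1$, let $\lambda(x)$ be the number of lists containing $x$, and set
\[
\alpha(x)=1+\lfloor d_F(x)/\Delta_1\rfloor\qquad\text{and}\qquad\beta(x)=1+\lfloor\lambda(x)/b\rfloor.
\]
Consider families of edge disjoint cherries $xuz$ with $u\notin Y_0$, $xu\in F'$ and $z\in L_2(u)$. Let $m(x,z)$ be the number of cherries in the family whose $F'$-edge ends at $x$ and whose list edge ends at $z$. Choose such a family $\cK$ which is maximal subject to
\[
m(x,z)\le\min\{\alpha(x),\beta(z)\}\qquad\text{for all $x$ and $z$.}
\]
The number of cherries with ends $x$ and $y$ is $m(x,y)+m(y,x)\le\alpha(x)+\beta(x)$. By Corollary~\ref{cor:cherries}, the union of $\cK$ decomposes into at most
\[
2\Lambda\Delta_0\left(2|Y_1|+\frac{2Cn}{\Delta_1}+\frac{Kn}{b}\right)\le\frac{\eps n}4
\]
cycles and edges.

For $z\in Z$, let $B(z)=\{x:m(x,z)=\beta(z)\}$. Since $\sum_xm(x,z)\le\lambda(z)$, we have $|B(z)|\le b$. Similarly, for each $x$, at most $\Delta_1$ vertices $z$ satisfy $m(x,z)=\alpha(x)$.

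Let $U$ be the set of vertices $u\notin Y_0$ on an edge of $F'$ not used by $\cK$, and let $A(u)$ be the set of other ends of these edges. As $K/2>\Delta_0+\Delta_0\Delta_1$, each $u\in U$ has a vertex $z_u\in L_2(u)$ such that $uz_u$ is unused and $m(x,z_u)<\alpha(x)$ for all $x\in A(u)$. No cherry $xuz_u$ with $x\in A(u)$ can be added to $\cK$, so $A(u)\subseteq B(z_u)$. This proves (i).

Note that $z_u\notin A(u)$, as $F$ contains no list edge. Let $A'(u)$ be whichever of $A(u)$ and $A(u)\cup\{z_u\}$ has even size. We now cover all the edges from $u$ to $A'(u)$, for $u\in U$. There are at most $2^{b+1}|Z|$ possible sets $A'(u)$. For each such set $A$, of size $a$ say, divide the vertices $u$ with $A'(u)=A$ into groups of size $a$, with fewer than $a$ left over.

Each group forms a copy of $K_{a,a}$ with $A$, and this decomposes into $a/2$ Hamilton cycles. (Label both sides by $\mathbb{Z}_a$, and take together the edges with differences $2i$ and $2i+1$.) This uses at most $|U|/2$ cycles in all. The vertices left over account for at most $2^{b+1}\rho n(\Delta_0+1)^2\le\eps n/4$ edges, which we take singly. This proves (ii).
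\end{proof}

\section{Cycle and path decompositions}\label{sec:proof}

Throughout this section, $\gamma$ is a sufficiently small constant multiple of $\eps$, and the constants implicit in $O(\gamma n)$ are absolute.

\subsection{Proof of Theorem~\ref{thm:main}(a)}

\head{Constants.}
Take $k_0$ from Lemma~\ref{lem:dense} for $\gamma$, and $C_*$ from Proposition~\ref{prop:structure} for $\gamma$ and $k_0$. We need the pieces to be very large compared with the average degree of the leftover edges, so we prepare several thresholds. Let $T=\lceil1/\gamma\rceil$. For $t=0,\dots,T-1$ in turn, let $K_t,b_t,\rho_t$ be given by Lemma~\ref{lem:absorb} for $\gamma$ and $C_t:=C_*+k_t+1800$, and then choose
\[
k_t,\,K_t,\,b_t,\,1/\rho_t\ll k_{t+1}.
\]
Finally, let $K=\max_tK_t$ and let $d$ be sufficiently large. Let $G$ be an $n$-vertex Eulerian graph with minimum degree at least $d$.

\head{The global reserve and the pieces.}
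Apply Lemma~\ref{lem:reserve} to $G$ with $\gamma$, $K$, $D=d$ and $U=V(G)$. This gives a set $Z_0$ with $|Z_0|\le\min_t\rho_tn/2$, and a \emph{global list} for each vertex outside $Z_0$. Remove the global list edges and apply Proposition~\ref{prop:structure}, obtaining at most $\gamma n$ cycles, a graph on $W$, a graph $F$, and pieces $H_i$ with cores $S_i$.

The orders of the pieces sum to at most $2n$. So for some $t<T$ the pieces with $k_t\le|H_i|<k_{t+1}$ have total order at most $2\gamma n$. Decompose these into at most $2\Lambda\gamma n$ cycles and edges. Call a piece \emph{small} if $|H_i|<k_t$ and \emph{large} if $|H_i|\ge k_{t+1}$. The small pieces have at most $k_tn$ edges in total. Let $n'$ be the total size of the cores of the large pieces.

\head{The large pieces.}
Let $H_i$ be large and write $k=|H_i|$. Apply Lemma~\ref{lem:reserve} to $H_i$ with $\gamma$, $K_t$, $D=k^{0.99}$ and $U=S_i$. This gives a set $Z_i\subseteq V(H_i)$ with $|Z_i|\le k^{0.02}$, and a \emph{private list} in $Z_i$ for each vertex of $S_i\setminus Z_i$. Remove the private list edges. Each vertex of $S_i\setminus Z_i$ loses only $K_t$ edges, so Lemma~\ref{lem:dense} applies with $S=S_i\setminus Z_i$. It gives at most $(\frac12+\gamma)k$ cycles, a graph on $W\cup Z_i\cup S_i^*$ with $|S_i^*|\le\gamma k$, and a graph $F_i$ with at most $900k$ edges and maximum degree at most $k^{0.97}$.

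By Proposition~\ref{prop:structure}(ii), the large pieces give at most $n'/2+O(\gamma n)$ cycles altogether. The set $W\cup\bigcup_i(Z_i\cup S_i^*)$ has $O(\gamma n)$ vertices. We decompose the union of the graphs obtained on this set, including the graph on $W$, into $O(\gamma n)$ cycles and edges.

\head{Absorption.}
Let $F^+$ be the union of $F$, the small pieces and the graphs $F_i$, so that $e(F^+)\le C_tn$. Let $Z$ be the union of $Z_0$ and the sets $Z_i$, so that $|Z|\le\rho_tn$. For $u\notin Z$, call its private list \emph{active} if $u$ is in the core of a large piece, and call its global list active otherwise. Apply Lemma~\ref{lem:absorb} to $F^+$ with the active lists, obtaining $U$ and the sets $B(z)$.

Consider a large piece $H_i$ of order $k$. Every edge of $F^+$ meeting $S_i$ belongs to $F$ or $F_i$. Hence each vertex has at most $k^{2/3}+k^{0.97}$ $F^+$-neighbours in $S_i$. By Lemma~\ref{lem:absorb}(i), every vertex of $U\cap S_i$ has an $F^+$-neighbour in $\bigcup_{z\in Z_i}B(z)$. Therefore
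\[
|U\cap S_i|\le b_tk^{0.02}\cdot2k^{0.97}\le\gamma k.
\]
It follows that $|U|\le n-n'+2\gamma n$. So Lemma~\ref{lem:absorb} uses at most $(n-n')/2+O(\gamma n)$ cycles and $\gamma n$ edges.

\head{The unused list edges.}
We have now decomposed $G$ into at most $n/2+O(\gamma n)$ cycles, a set $E$ of $O(\gamma n)$ single edges, and the unused list edges. Every list which is not active is untouched and has even size. All lists are subsets of $Z$, so the only list edges at a vertex $u\notin Z$ are its own. Since $d_G(u)$ is even, the active list of $u$ has an even number of unused edges unless $u$ is on an edge of $E$.

By taking at most $2|E|$ further single edges, we make the number of unused edges even in every list. Lemma~\ref{lem:reserve}, applied to the global lists and to the private lists of each large piece, decomposes the unused edges into at most $3\gamma n$ cycles and edges.

There are now at most $n/2+O(\gamma n)$ cycles and $O(\gamma n)$ single edges. The single edges form an Eulerian graph, and any decomposition of it into cycles completes the proof.\qed

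\subsection{Proof of Theorem~\ref{thm:main}(b)}
We first allow some vertices of low degree in part (a).

\begin{corollary}\label{cor:low}
For every $\eps>0$ there is $d_0$ such that every $n$-vertex Eulerian graph with $m$ vertices of degree below $d_0$ decomposes into at most $(\frac12+\eps)n+d_0m$ cycles.
\end{corollary}

\begin{proof}
Assume $\eps\le\frac12$, and let $d_0$ be even and large enough for Theorem~\ref{thm:main}(a). At each of the $m$ vertices, attach a copy of $K_{d_0+1}$ whose other vertices are new. The resulting graph decomposes into at most $(\frac12+\eps)(n+d_0m)$ cycles, and each cycle lies in the original graph or in one of the cliques.
\end{proof}

For part (b), take $d_0$ from Corollary~\ref{cor:low} for $\eps/2$, and let $G$ have minimum degree at least $d_0+4d_0/\eps$. Write $G$ as the edge disjoint union of a spanning Eulerian graph $G_0$ and a forest. A vertex of degree below $d_0$ in $G_0$ has degree above $4d_0/\eps$ in the forest, so there are at most $\eps n/(2d_0)$ such vertices. Hence $G_0$ decomposes into at most $(\frac12+\eps)n$ cycles, while the forest has at most $n-1$ edges.\qed

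\subsection{Proof of Theorem~\ref{thm:main}(c)}
Let $s=\lceil1/\gamma\rceil$ and $\ell=4s^2$, and choose $\ell\ll K\ll d$ with $K$ even. Apply Lemma~\ref{lem:reserve} with $\gamma$, $K$, $D=d$ and $U=V(G)$, obtaining $Z$ and the lists. By Theorem~\ref{thm:lovasz}, the edges other than the list edges decompose into at most $n/2$ paths and cycles. We turn these cycles into paths in three stages, creating only $O(\gamma n)$ extra paths.

Suppose first that the remaining cycles have at least $4sn$ edges. Their union then has a subgraph of minimum degree at least $4s$. In it we can greedily find a path with $s$ edges, all from different cycles, since fewer than $3s$ edges are forbidden at each step. Taking this as an extra path turns $s$ cycles into paths, so we can do this at most $\gamma n$ times. When we stop, at most $\gamma n$ of the remaining cycles are longer than $\ell$. Cut each of these into two paths.

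Next, suppose a vertex $y$ lies on $2\ell+1$ remaining cycles $C_i$, and choose an edge $yu_i$ of each. The vertices $u_i$ are distinct, and each $C_i$ contains fewer than $\ell$ of them. As there are $\ell(2\ell+1)$ pairs of indices, some pair $i\ne j$ has $u_j\notin C_i$ and $u_i\notin C_j$. Exchanging the edges $yu_i$ and $yu_j$ turns both cycles into paths. Repeat this until every vertex is on at most $2\ell$ cycles. At most $2\ell|Z|\le\gamma n$ cycles then meet $Z$, and we cut each of these into two paths.

Finally, remove an edge $uv$ from each remaining cycle. Extend the resulting path at $u$ and $v$ by unused list edges leading to distinct vertices of $Z$. The removed edges form a graph $F$ which avoids $Z$ and has maximum degree at most $2\ell$. Each $u\notin Z$ has $K-d_F(u)$ unused list edges, so Corollary~\ref{cor:cover} decomposes $F$ and some of them into at most $\gamma n$ cycles and edges.

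Before this last step, each $u\notin Z$ was on exactly $K$ edges which were in $F$ or were unused list edges. So now $u$ has an even number of unused list edges unless it is on one of the single edges. After taking at most $2\gamma n$ more single edges, we can use Lemma~\ref{lem:reserve} to decompose the unused list edges into at most $\gamma n$ cycles and edges. Cutting each new cycle into two paths gives at most $n/2+O(\gamma n)$ paths in total.\qed

\section{Concluding remarks}\label{sec:final}

\head{Lower bounds.}
Counting edges shows that $K_n$ needs at least $\frac n2$ paths for $n\ge2$, and at least $\frac{n-1}2-C$ cycles if $Cn$ single edges are allowed. So the constant $\frac12$ is optimal throughout Theorems~\ref{thm:all} and~\ref{thm:main}. For the total number of cycles and edges, we recall the example in~\cite[Section~6]{bm}. If $a$ is odd and $n\ge2a$, then any decomposition of $K_{a,n-a}$ has at least $n-a$ single edges, and its cycles have length at most $2a$. It therefore has at least $(\frac32-\frac1{2a})(n-a)$ parts. As this graph has minimum degree $a$, the total of $(\frac32+\eps)n$ in Theorem~\ref{thm:main}(b) is asymptotically optimal.

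\head{The full conjecture.}
Suppose some $m$-vertex Eulerian graph violates Conjecture~\ref{conj:hajos}, so that it needs at least $m/2$ cycles. Gluing $t\ge2$ copies at one vertex gives an Eulerian graph on $n=t(m-1)+1$ vertices which needs at least $\frac n2+\frac{t-1}2$ cycles. Thus Theorem~\ref{thm:main}(a) without the degree condition would imply the conjecture, even if it were known only for large $n$. Now attach a copy of $K_{d+1}$ at every vertex, for any even $d$. This adds $dn$ vertices and at least $dn/2$ cycles. The result has minimum degree at least $d$ and still needs more cycles than half its order. Thus Theorem~\ref{thm:main}(a) with $\eps=0$, for any one value of $d$, would also imply the conjecture.

\head{Further questions.}
The optimal constant in the Erd\H{o}s--Gallai problem for graphs of small minimum degree remains unknown. A natural intermediate step towards Conjecture~\ref{conj:hajos} is to prove Theorem~\ref{thm:all} with $\eps=0$, that is, to decompose every $n$-vertex graph into at most $\frac n2$ cycles and $O(n)$ edges. Our value of $d$ in Theorem~\ref{thm:main} grows very quickly as $\eps\to0$, and it would also be interesting to make it polynomial in $1/\eps$.

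\end{document}
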